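\documentclass{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\supp}{supp}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tG}{\widetilde{G}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
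\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\title{Integral central extensions of Hamiltonian and\\ volume-preserving diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every central extension by $\Z$ of the group of Hamiltonian diffeomorphisms, or of exact volume-preserving diffeomorphisms, of a closed manifold is a covering group. No continuity or measurability is assumed. The argument takes place in a Polish group of time-dependent potentials. It follows that the discrete group of area-preserving diffeomorphisms of a closed surface of genus at least two has the same second integral cohomology as the mapping class group.
\end{abstract}

\tableofcontents

\section{Introduction}

A topological group $G$ has two classifying spaces: $BG$, which classifies bundles, and $BG^\delta$, which classifies flat bundles and computes the cohomology of the underlying discrete group $G^\delta$. Milnor conjectured that for finite-dimensional Lie groups they have the same cohomology with finite coefficients \cite{Mil83}, and the same comparison has been proposed for groups of symplectic and Hamiltonian diffeomorphisms \cite{Nar20}. Here we solve the comparison problem for Hamiltonian and volume-preserving diffeomorphisms in degree two with integer coefficients. In other words, we classify their abstract central extensions by $\Z$.

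Let $M$ be a closed connected manifold of dimension $n$. Let $G$ be either the group $\Ham(M,\omega)$ of Hamiltonian diffeomorphisms for a symplectic form $\omega$ or, if $n\geq 3$, the group $\Diff_\ex(M,\mu)$ of exact volume-preserving diffeomorphisms for a volume form $\mu$. The universal cover
\begin{equation}\label{eq:cover}
\pi_1(G)\longrightarrow \tG\longrightarrow G
\end{equation}
is a central extension. We prove that every central extension of $G^\delta$ by $\Z$ is obtained from \eqref{eq:cover} by a unique homomorphism $\pi_1(G)\to\Z$, so that
\begin{equation}\label{eq:main}
H^2(G^\delta;\Z)\cong\Hom(\pi_1(G),\Z)\cong H^2(BG;\Z).
\end{equation}
The same holds with $\Z$ replaced by any countable torsion-free abelian group $A$ that does not contain $\Q$.

In degree one, the homology of $G^\delta$ vanishes by the theorems of Thurston and Banyaga \cite{Ban78,Ban97}. In degree two, the continuous cohomology of the corresponding Lie algebras was determined in \cite{JV16,JRV24}, but this says nothing about discontinuous cocycles on the groups. McDuff \cite{McD82} expressed the homology of the volume-preserving groups in terms of a Haefliger classifying space, whose relevant homotopy group is unknown. For a closed surface $\Sigma_g$ of genus $g\geq 3$, Kotschick and Morita constructed a surjection
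\begin{equation}\label{eq:KM}
H_2(\Symp(\Sigma_g)^\delta;\Z)\longrightarrow \Z\oplus S^2_\Q\R
\end{equation}
and asked whether it is injective \cite[Problem 23]{KM07}. Nariman \cite{Nar16} translated the rational form of their question into one about the Haefliger space. To our knowledge, the group $H^2(G^\delta;\Z)$ had not been determined for any $M$, not even for the two-sphere.

The difficulty is that an abstract cocycle cannot be differentiated, and that a conservative diffeomorphism cannot be cut off by a bump function. To obtain cut-offs, we replace $G$ by a group $\cP$ of time-dependent potentials, which is also a module over $C^\infty(M)$. We then prove in turn that the extension is local, that it is trivial over small balls, and that the local trivializations can be glued. The use of potentials and this three-step scheme appear for continuous Lie algebra cocycles in \cite{JRV24}. For an abstract group extension, we get local triviality from a divisibility argument in the style of Specker \cite{Spe50} and Dudley \cite{Dud61}. If there were arbitrarily small relations in $G$ that do not lift, then rows of translated copies of them could be assembled into uncountably many relations with distinct values in $A$.

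As an application, we show that for $g\geq 4$ the signature is, up to a factor, the only integer-valued characteristic number of flat area-preserving $\Sigma_g$-bundles over surfaces, and that the kernel of \eqref{eq:KM} has no nonzero homomorphism to $\Z$. We do not decide whether this kernel is zero, and we do not treat finite coefficients.

Here is an outline of the paper.
\begin{itemize}
\item Section~\ref{sec:pot} introduces the group $\cP$ and recalls the theorems of Thurston and Banyaga.
\item Section~\ref{sec:perf} shows that a small diffeomorphism is a product of a bounded number of commutators of small diffeomorphisms.
\item Section~\ref{sec:closed} contains the proof that all central extensions of $\tG$ by $A$ split.
\item Section~\ref{sec:results} derives \eqref{eq:main}, together with its counterpart for the full groups $\Symp(M,\omega)$ and $\Diff(M,\mu)$.
\item Section~\ref{sec:surfaces} applies this to flat surface bundles.
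\end{itemize}
Appendix~\ref{app} proves the two facts about the coefficient group that we use.

\section{The topological group of potentials}\label{sec:pot}

Throughout, $M$ is closed and connected, diffeomorphisms are smooth, and groups of diffeomorphisms carry the $C^\infty$-topology. We treat two cases simultaneously.
\begin{itemize}
\item[(V)] $n\geq 3$, $\mu$ is a volume form, $\cG=\Diff(M,\mu)$ and $G=\Diff_\ex(M,\mu)$.
\item[(H)] $n\geq 2$, $\omega$ is a symplectic form, $\mu=\omega^{n/2}$, $\cG=\Symp(M,\omega)$ and $G=\Ham(M,\omega)$.
\end{itemize}
Thus $G$ consists of the time-one maps of time-dependent vector fields $X_t$ for which $\iota_{X_t}\mu$, respectively $\iota_{X_t}\omega$, is exact.

\subsection{Potentials}

In case (V), a \emph{potential} is a form $a\in\Omega^{n-2}(M)$, and its vector field $X_a$ is defined by $\iota_{X_a}\mu=da$. In case (H), a potential is a form $a\in\Omega^{n-1}(M)$, and $X_a$ is defined by
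\[
da=h_a\,\mu,\qquad \iota_{X_a}\omega=dh_a .
\]
In both cases $a\mapsto X_a$ is a linear differential operator that commutes with the action of $\cG$. By Hodge theory, every smooth family of exact divergence-free, respectively Hamiltonian, vector fields comes from a smooth family of potentials.

We use the same definitions on $\R^n$ with its standard volume or symplectic form, and we write $B_r\subset\R^n$ for the closed ball of radius $r$ around the origin. Every point of $M$ has a chart in which the structure is standard. In such a chart, a constant vector field has a polynomial potential. Cutting it off, we see that local translations are realized by elements of $G$. In particular, $G$ acts transitively on $M$.

\subsection{The group law}

Let $\cP$ be the separable Fr\'echet space of smooth families $\alpha=(\alpha_t)_{t\in[0,1]}$ of potentials. We denote by $\varphi^\alpha_t$ the flow of $X_{\alpha_t}$, and put $\Phi(\alpha)=\varphi^\alpha_1$. The usual composition rule for Hamiltonians makes sense for potentials:
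\begin{equation}\label{eq:law}
(\alpha*\beta)_t=\alpha_t+(\varphi^\alpha_t)_*\beta_t .
\end{equation}
The support of $\alpha$ is the closure of the union of the supports of the $\alpha_t$. For compact $K\subseteq M$, let $\cP_K$ be the closed linear subspace of all $\alpha$ with $\supp\alpha\subseteq K$.

\begin{Proposition}\label{prop:group}
The product \eqref{eq:law} makes $\cP$ a Polish group with identity element $0$, and $\Phi\colon\cP\to G$ is a continuous surjective homomorphism. Moreover:
\begin{itemize}
\item[(i)] Each $\cP_K$ is a closed subgroup.
\item[(ii)] For $f\in\cG$, the push-forward $f_*$ is a continuous automorphism of $\cP$, and $\Phi(f_*\alpha)=f\Phi(\alpha)f^{-1}$.
\item[(iii)] If $K\cap K'$ has empty interior, then $\alpha*\beta=\alpha+\beta=\beta*\alpha$ for $\alpha\in\cP_K$ and $\beta\in\cP_{K'}$.
\end{itemize}
\end{Proposition}

\begin{proof}
The vector field of $\alpha*\beta$ is $X_{\alpha_t}+(\varphi^\alpha_t)_*X_{\beta_t}$, so $\varphi^{\alpha*\beta}_t=\varphi^\alpha_t\varphi^\beta_t$. This gives associativity and shows that $\Phi$ is multiplicative. The inverse of $\alpha$ is $-(\varphi^\alpha_t)^*\alpha_t$. All these operations are continuous, because flows depend continuously on vector fields in the $C^\infty$-topology. Statement (i) holds because the flow of $\alpha\in\cP_K$ preserves $K$, and (ii) follows from naturality.

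For (iii), note that $\alpha$ vanishes with all its derivatives on the closure of $M\setminus K$, which contains the interior of $K'$. Hence $\varphi^\alpha_t$ is the identity on the interior of $K'$. Since $\beta_t$ vanishes outside this interior, $(\varphi^\alpha_t)_*\beta_t=\beta_t$. The same holds with $\alpha$ and $\beta$ exchanged.
\end{proof}

As a Fr\'echet space, $\cP_K$ is contractible and locally contractible. This allows us to use the \emph{monodromy principle} \cite[Ch.~II, \S VII]{Che46}. Let $P$ be a connected, locally path-connected and simply connected topological group, and let $s$ be a map from an identity neighbourhood $W\subseteq P$ to an abstract group, with $s(ab)=s(a)s(b)$ whenever $a,b,ab\in W$. Then $s$ agrees near the identity with a homomorphism defined on all of $P$.

\subsection{The theorems of Thurston and Banyaga}

The groups $\cP_K$ are also defined for compact $K\subset\R^n$. Put
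\[
L=\bigcup_{R>0}\Phi(\cP_{B_R})\subset\Diff_c(\R^n).
\]
By the Poincar\'e lemma with compact supports, $L$ is in case (V) the group of time-one maps of compactly supported volume-preserving isotopies. In case (H), it is the group of time-one maps of compactly supported Hamiltonians $h_t$ with $\int h_t\mu=0$ for all $t$. This is the kernel of the Calabi homomorphism. Indeed, suppose that $c(t)=\int_0^t\int h_s\mu\,ds$ vanishes at $t=1$, and let $\psi_t$ be the flow of a bump function of integral one. Composing the flow of $h_t$ with the loop $\psi_{-c(t)}$ makes the integral vanish for all $t$.

Let $\cG_0$ be the identity component of $\cG$. Put $\cV=H^{n-1}(M;\R)$ in case (V), and $\cV=H^1(M;\R)$ in case (H).

\begin{Theorem}[Thurston, Banyaga; see \cite{Ban78} and {\cite[Chapters 3--5]{Ban97}}]\label{thm:TB}
The group $L$ is simple and perfect. The universal cover $\tG$ is perfect, and the flux homomorphism gives an exact sequence
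\[
1\longrightarrow\tG\longrightarrow\widetilde{\cG}_0\longrightarrow\cV\longrightarrow 0 .
\]
\end{Theorem}

The image of $\pi_1(\cG_0)$ in $\cV$ is discrete. In case (V) it consists of integral classes multiplied by the volume of $M$, and in case (H) this is Ono's theorem \cite{Ono06}. Consequently $G$ is a closed, locally contractible subgroup of $\Diff(M)$, and in particular a Polish group. By the open mapping theorem for Polish groups, $\Phi$ is open. Since $\cP$ is simply connected, $\Phi$ lifts to a continuous open homomorphism
\[
q\colon\cP\longrightarrow\tG .
\]
If $\tilde f\in\tG$ lies over $f\in G$, then $q(f_*\alpha)=\tilde f q(\alpha)\tilde f^{-1}$, by uniqueness of continuous lifts.

\section{Perfectness near the identity}\label{sec:perf}

In this section we work on $\R^n$. We deduce from the simplicity of $L$ that small elements are products of boundedly many commutators of small elements. For a $2m$-tuple in a group, we write
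\[
w_m(a_1,b_1,\dots,a_m,b_m)=[a_1,b_1]\cdots[a_m,b_m].
\]

\subsection{Null sequences}

Consider the group of sequences in $L$, where two sequences are identified if they eventually agree. It contains $L$ as the subgroup of constant sequences. Let $\cN$ be the subgroup of all sequences $(\Phi(\alpha_k))_k$ such that $\alpha_k\to0$ in $\cP_{B_R}$ for some $R$. It is normalized by $L$, and $\cN\cap L=\{1\}$. The semidirect product $\cN\rtimes L$ contains $(\Phi(\beta_k))_k$ for every convergent sequence $(\beta_k)$ in $\cP_{B_R}$.

\begin{Lemma}\label{lem:trivialaction}
The group $L$ acts trivially on the abelianization $\cN^{\mathrm{ab}}$.
\end{Lemma}

\begin{proof}
The kernel of the action is a normal subgroup of the simple group $L$, so it suffices to find one nontrivial element in it. Choose a time-independent, compactly supported potential $\xi$ with $h=\Phi(\xi)\neq1$. For $N\geq1$, the potential $\tau_N=\xi/N$ satisfies $\Phi(\tau_N)^N=h$.

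Let $f=(\Phi(\alpha_k))_k\in\cN$, where $\alpha_k\to 0$ in $\cP_{B_R}$ and $R$ is so large that $\xi\in\cP_{B_R}$. With powers taken for the product $*$, put
\[
F_N(\alpha)=\alpha*(\tau_N*\alpha*\tau_N^{-1})*\cdots*(\tau_N^{N-1}*\alpha*\tau_N^{-(N-1)}).
\]
For fixed $N$ we have $F_N(\alpha_k)\to0$. Hence $F_{N_k}(\alpha_k)\to0$ for some sequence $N_k\to\infty$ that grows slowly enough. The sequences $u=(\Phi(F_{N_k}(\alpha_k)))_k$ and $t=(\Phi(\tau_{N_k}))_k$ then belong to $\cN$, and
\[
u\cdot hfh^{-1}=f\cdot tut^{-1},
\]
since the $k$-th term on both sides is $\prod_{j=0}^{N_k}t_k^jf_kt_k^{-j}$. Thus $hfh^{-1}$ and $f$ have the same class in $\cN^{\mathrm{ab}}$.
\end{proof}

\begin{Lemma}\label{lem:Nperfect}
The group $\cN$ is perfect.
\end{Lemma}

\begin{proof}
Let $f=(\Phi(\alpha_k))_k$ with $\alpha_k\to0$ in $P=\cP_{B_{R_0}}$. For positive integers $m$ and $R$, consider the closed set
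\[
Z_{m,R}=\{(\alpha,a)\in P\times(\cP_{B_R})^{2m}\,;\,\Phi(\alpha)=w_m(\Phi(a))\}
\]
and its projection $\pr\colon Z_{m,R}\to P$. Since $L$ is perfect, the images of these countably many projections cover $P$. By Baire's theorem, $\pr(Z)$ is non-meagre for some $Z=Z_{m,R}$. There is a point $z\in Z$ all of whose neighbourhoods have non-meagre image, since otherwise $Z$ would be covered by countably many open sets with meagre image.

If $O$ is an open neighbourhood of $z$ in $Z$, then $\pr(O)$ is analytic, so it has the Baire property. By Pettis' theorem \cite[Theorem 9.9]{Kec95}, the set $\pr(O)*\pr(O)^{-1}$ is a neighbourhood of $0$ in $P$. Letting $O$ run through a countable neighbourhood basis, we can write
\[
\alpha_k=\beta_k*\gamma_k^{-1}
\]
for all large $k$, where $(\beta_k,b_k)$ and $(\gamma_k,c_k)$ converge to $z$ in $Z$. Then $\Phi(\alpha_k)=w_m(\Phi(b_k))\,w_m(\Phi(c_k))^{-1}$, so $f$ is a product of commutators in $\cN\rtimes L$. By Lemma~\ref{lem:trivialaction}, the quotient map $\cN\to\cN^{\mathrm{ab}}$ extends to a homomorphism $\cN\rtimes L\to\cN^{\mathrm{ab}}$. The class of $f$ in $\cN^{\mathrm{ab}}$ is therefore zero.
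\end{proof}

\subsection{Small commutators}

A diagonal argument now makes the number of commutators uniform.

\begin{Theorem}\label{thm:small}
There are integers $m,R\geq1$ with the following property. For every $r>0$ and every neighbourhood $V$ of $0$ in $\cP_{B_{Rr}}$, there is a neighbourhood $W$ of $0$ in $\cP_{B_r}$ such that
\[
\Phi(W)\subseteq w_m\big(\Phi(V)^{2m}\big).
\]
\end{Theorem}

\begin{proof}
Let $D$ be the dilation by $r$. Then $D_*X_a=X_{r^cD_*a}$, with $c=n$ in case (V) and $c=n+2$ in case (H). So $\alpha\mapsto r^cD_*\alpha$ is an isomorphism of topological groups $\cP_{B_R}\to\cP_{B_{Rr}}$ that covers conjugation by $D$, and we may assume that $r=1$.

Suppose that the statement fails for $m=R=j$, for every $j$. Then there are neighbourhoods $V_j$ of $0$ in $\cP_{B_j}$ such that $0$ is in the closure of each of the sets
\[
Y_j=\{\alpha\in\cP_{B_1}\,;\,\Phi(\alpha)\notin w_j(\Phi(V_j)^{2j})\}.
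\]
Choose a sequence $\alpha_k\to0$ in $\cP_{B_1}$ that visits every $Y_j$ infinitely often. By Lemma~\ref{lem:Nperfect}, there is a $j$ for which $(\Phi(\alpha_k))_k$ is a product of $j$ commutators of elements of $\cN$, all represented by null sequences in $\cP_{B_j}$. Then $\alpha_k\notin Y_j$ for all large $k$, a contradiction.
\end{proof}

\begin{Remark}
Local perfectness with smooth dependence of the factors was proved for full diffeomorphism groups in \cite{HRT13}, and for Hamiltonian groups by Edtmair \cite{Edt25}. We need no regularity of the factors, and the argument above covers case (V) as well.
\end{Remark}

\section{Central extensions of the universal cover split}\label{sec:closed}

From now on, $A$ denotes a countable torsion-free abelian group that does not contain $\Q$. We fix a central extension of abstract groups
\[
1\longrightarrow A\longrightarrow E\stackrel{p}{\longrightarrow}\tG\longrightarrow1 ,
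\]
and we will show that it splits. We write $A$ additively. By Lemma~\ref{lem:dudley}, a homomorphism from a Polish group to $A$ has open kernel. Since $\cP_K$ is connected, it follows that
\begin{equation}\label{eq:nohom}
\Hom(\cP_K,A)=0\qquad\text{for every compact }K\subseteq M.
\end{equation}

\subsection{Locality}

For $\alpha,\beta\in\cP$, let $\langle\alpha,\beta\rangle\in E$ be the commutator of lifts of $q(\alpha)$ and $q(\beta)$. It is independent of the lifts.

\begin{Lemma}\label{lem:local}
If $K\cap K'$ has empty interior, then $\langle\alpha,\beta\rangle=1$ for all $\alpha\in\cP_K$ and $\beta\in\cP_{K'}$.
\end{Lemma}

\begin{proof}
By Proposition~\ref{prop:group}(iii), $\langle\alpha,\beta\rangle$ lies in the central subgroup $A$. For fixed $\beta$, the map $\alpha\mapsto\langle\alpha,\beta\rangle$ is then a homomorphism $\cP_K\to A$, which is trivial by \eqref{eq:nohom}.
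\end{proof}

\begin{Definition}
A \emph{relation of genus $g$} is a tuple $x=(\alpha_1,\beta_1,\dots,\alpha_g,\beta_g)\in\cP^{2g}$ with $w_g(q(x))=1$. Its \emph{support} is the union of the supports of its entries, and its \emph{value} is
\[
e(x)=\langle\alpha_1,\beta_1\rangle\cdots\langle\alpha_g,\beta_g\rangle\in A.
\]
\end{Definition}

Relations of a fixed genus have the following properties.
\begin{itemize}
\item[(R1)] They form a closed subset of $\cP^{2g}$.
\item[(R2)] If $x$ is a relation and $f\in G$, then $f_*x$ is a relation and $e(f_*x)=e(x)$.
\item[(R3)] If the supports of the relations $x$ and $y$ meet in a set with empty interior, then $x+y$ is a relation and $e(x+y)=e(x)+e(y)$.
\end{itemize}
Indeed, (R1) holds because $q$ is continuous. In (R2), the two values are conjugate in $E$ and central. Property (R3) follows from Proposition~\ref{prop:group}(iii) and Lemma~\ref{lem:local}, since lifts of the entries of $x$ commute with lifts of the entries of $y$. We stress that $e$ is not known to be continuous.

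\subsection{Local triviality}

We fix a chart of $M$ in which the structure is standard, and use it to regard a ball $B_\rho$ as a subset of $M$. The next proposition is the main step of the proof.

\begin{Proposition}\label{prop:vanish}
For every $g$ there are $0<r\leq\rho$ and a neighbourhood $V$ of $0$ in $\cP_{B_r}$ such that $e(x)=0$ for all relations $x\in V^{2g}$.
\end{Proposition}

\begin{proof}
Suppose not. Then for every small $r$ there are relations of genus $g$ with nonzero value that are supported in $B_r$ and arbitrarily close to $0$. Since local translations are realized in $G$, property (R2) shows that the same holds for the small balls around any interior point of $B_\rho$. Let $\|\cdot\|_1\leq\|\cdot\|_2\leq\cdots$ be norms that define the topology of $\cP$, extended to tuples by taking the maximum.

\paragraph{Step 1: rows of copies.}
Choose pairwise disjoint closed balls $C_k=c_k+B_{2\rho_k}$, $k\geq 1$, in the interior of $B_\rho$, converging to a point $c$ that lies in none of them. Choose time-independent potentials $\xi_k\in\cP_{C_k}$ with $X_{\xi_k}=\partial_1$ on $c_k+B_{\rho_k}$.

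Put $N_1=1$. Given $N_k$, we make three choices in the following order.
\begin{enumerate}
\item Choose $r_k>0$ such that $3N_kr_k<\rho_k$ and $\|3r_k\xi_k\|_k\leq2^{-k}$. Put $t_k=\Phi(3r_k\xi_k)$ and $D_k=c_k+B_{r_k}$. For $0\leq j<N_k$, the map $t_k^j$ translates $D_k$ by $3jr_k$ in the first coordinate direction. The balls $t_k^j(D_k)$ are therefore pairwise disjoint and contained in $C_k$.
\item Choose a relation $x_k$ of genus $g$, supported in $D_k$ and with $z_k:=e(x_k)\neq0$, which is so small that its translates $x_{k,j}=(t_k^j)_*x_k$ satisfy
\[
\|x_{k,j}\|_k\leq 2^{-k}/N_k\qquad(0\leq j<N_k).
\]
\item Choose a multiple $N_{k+1}$ of $N_k$ with $N_kz_k\notin N_{k+1}A$. This is possible by Lemma~\ref{lem:count}(i).
\end{enumerate}
The series $\sum_k3r_k\xi_k$ converges in $\cP$. Its time-one map is an element $t\in G$ that agrees with $t_k$ on $C_k$ for every $k$.

\paragraph{Step 2: infinite sums.}
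Every subfamily of the $x_{k,j}$ is summable in $\cP^{2g}$, and its sum is a relation of genus $g$ by (R3) and (R1). In particular, each subset $S\subseteq\N$ gives a relation
\[
x_S=\sum_{k\in S}\ \sum_{0\leq j<N_k}x_{k,j}.
\]

\paragraph{Step 3: divisibility of the tail.}
Fix $l\geq 1$, write $N=N_{l+1}$, and consider the relation
\[
y=\sum_{k\in S,\ k>l}\ \ \sum_{0\leq j<N_k,\ N\mid j}x_{k,j}.
\]
Since $N$ divides $N_k$ for all $k>l$, we have
\[
x_S=\sum_{k\in S,\ k\leq l}\ \sum_{0\leq j<N_k}x_{k,j}\;+\;\sum_{i=0}^{N-1}(t^i)_*y .
\]
The right-hand side is a \emph{finite} sum of relations, and the supports of any two of them meet at most in the point $c$. Hence (R3) and (R2) give
\[
e(x_S)=\sum_{k\in S,\ k\leq l}N_kz_k+N_{l+1}\,e(y).
\]
This holds for all $S$ and $l$, so the elements $u_S=e(x_S)$ contradict Lemma~\ref{lem:count}(ii).
\end{proof}

By a \emph{lift over $K$} we mean a homomorphism $s_K\colon\cP_K\to E$ with $p\circ s_K=q$. The quotient of two lifts is a homomorphism to $A$, so by \eqref{eq:nohom} there is at most one lift over $K$. We fix a Riemannian metric on $M$.

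\begin{Theorem}\label{thm:localtriv}
There is a $\delta>0$ such that a lift exists over every compact $K\subseteq M$ of diameter at most $\delta$.
\end{Theorem}

\begin{proof}
Take $m$ and $R$ from Theorem~\ref{thm:small}, and then $r$ and $V$ from Proposition~\ref{prop:vanish} with $g=3m$. Let $U$ be an identity neighbourhood in $\tG$ that maps injectively to $G$, and shrink $V$ so that $w_m(q(V)^{2m})\subseteq U$. Put $B=B_{r/R}$. By Theorem~\ref{thm:small}, there is a neighbourhood $W$ of $0$ in $\cP_B$ such that for every $\alpha\in W$ we can choose
\[
a(\alpha)=(\alpha_1,\beta_1,\dots,\alpha_m,\beta_m)\in V^{2m}\quad\text{with}\quad\Phi(\alpha)=w_m(\Phi(a(\alpha))).
\]
We may assume that $q(W)\subseteq U$, and then $q(\alpha)=w_m(q(a(\alpha)))$ as well. Define
\[
s(\alpha)=\langle\alpha_1,\beta_1\rangle\cdots\langle\alpha_m,\beta_m\rangle ,
\]
so that $p(s(\alpha))=q(\alpha)$.

Suppose that $\alpha$, $\beta$ and $\alpha*\beta$ lie in $W$. Concatenating $a(\alpha)$, $a(\beta)$ and the reverse of $a(\alpha*\beta)$ gives a relation in $V^{6m}$, whose value is $s(\alpha)s(\beta)s(\alpha*\beta)^{-1}$. This value is trivial by Proposition~\ref{prop:vanish}. By the monodromy principle, $s$ agrees near $0$ with a homomorphism $s_B\colon\cP_B\to E$. It is a lift, because every neighbourhood of $0$ generates $\cP_B$.

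For $f\in G$ and any $\hat f\in E$ over $f$, the map $\alpha\mapsto\hat f\,s_B(f^{-1}_*\alpha)\,\hat f^{-1}$ is a lift over $f(B)$. Since $G$ is transitive, the interiors of the sets $f(B)$ cover $M$. Any $\delta$ below a Lebesgue number of this cover has the required property.
\end{proof}

If $\supp\alpha$ has diameter at most $\delta$, we write $s(\alpha)=s_{\supp\alpha}(\alpha)$. By uniqueness of lifts, $s$ restricts to $s_K$ on $\cP_K$ for every compact $K$ of diameter at most $\delta$.

\subsection{Global triviality}

We now glue the local lifts, using the linear structure of $\cP$. Put $\varepsilon=\delta/10$, and write $K^+$ for the closed $\varepsilon$-neighbourhood of a compact set $K$. Let
\[
\cU=\{\alpha\in\cP\,;\,|X_{\alpha_t}|<\varepsilon\text{ on }M\text{ for all }t\}.
\]
This is a neighbourhood of $0$, and the flows of its elements move points by less than $\varepsilon$. By \eqref{eq:law}, we have $(\alpha^{-1}*(\alpha+u))_t=(\varphi^\alpha_t)^*u_t$, and hence
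\begin{equation}\label{eq:transition}
\alpha^{-1}*(\alpha+u)\in\cP_{K^+}\qquad\text{for }\alpha\in\cU,\ u\in\cP_K .
\end{equation}
If $\alpha\in\cU$ and $\supp u$ has diameter at most $8\varepsilon$, we can therefore define
\[
\theta(\alpha,u)=s\big(\alpha^{-1}*(\alpha+u)\big)\in E.
\]
We call $u$ \emph{narrow} if its support has diameter at most $3\varepsilon$.

\begin{Lemma}\label{lem:square}
Let $u$ and $v$ be narrow, and suppose that $\alpha$, $\alpha+u$ and $\alpha+v$ lie in $\cU$. Then
\[
\theta(\alpha,u)\,\theta(\alpha+u,v)=\theta(\alpha,v)\,\theta(\alpha+v,u).
\]
If $\supp u\cup\supp v$ has diameter at most $8\varepsilon$, both sides are equal to $\theta(\alpha,u+v)$.
\end{Lemma}

\begin{proof}
Let $K=\supp u$ and $K'=\supp v$, and put
\begin{align*}
a&=\alpha^{-1}*(\alpha+u), & b'&=(\alpha+u)^{-1}*(\alpha+u+v),\\
b&=\alpha^{-1}*(\alpha+v), & a'&=(\alpha+v)^{-1}*(\alpha+u+v).
\end{align*}
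Then $a*b'=b*a'=\alpha^{-1}*(\alpha+u+v)$. By \eqref{eq:transition}, we have $a,a'\in\cP_{K^+}$ and $b,b'\in\cP_{K'^+}$.

If $K\cup K'$ has diameter at most $8\varepsilon$, then $s$ is a homomorphism on $\cP_{(K\cup K')^+}$, and both statements follow. Otherwise the distance from $K$ to $K'$ exceeds $2\varepsilon$, so $K^+$ and $K'^+$ are disjoint. The equation $a*b'=b*a'$ then reads $a+b'=b+a'$, which forces $a=a'$ and $b=b'$. Finally, $s(a)$ and $s(b)$ commute by Lemma~\ref{lem:local}.
\end{proof}

\begin{Proposition}\label{prop:global}
There is a homomorphism $\sigma\colon\cP\to E$ with $p\circ\sigma=q$.
\end{Proposition}

\begin{proof}
Call a list $(u_1,\dots,u_k)$ of narrow elements \emph{admissible} if the sum of each of its subfamilies lies in $\cU$. For such a list, put
\[
\Theta(u_1,\dots,u_k)=\theta(0,u_1)\,\theta(u_1,u_2)\cdots\theta(u_1+\dots+u_{k-1},u_k).
\]
This element lies over $q(u_1+\dots+u_k)$. By Lemma~\ref{lem:square}, it does not change if we permute the list. Nor does it change if we replace several entries, supported in one set of diameter at most $3\varepsilon$, by their sum.

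Let $\chi_1,\dots,\chi_d$ be a partition of unity on $M$ whose supports have diameter at most $\varepsilon$. Choose a neighbourhood $\cW$ of $0$ in $\cP$ such that
\[
\sum_{i\in I}\chi_i\alpha+\sum_{j\in J}\chi_j\beta\in\cU\qquad\text{for all }\alpha,\beta\in\cW\text{ and }I,J\subseteq\{1,\dots,d\}.
\]
In particular $\cW\subseteq\cU$. For $\alpha\in\cW+\cW$, define
\[
\sigma(\alpha)=\Theta(\chi_1\alpha,\dots,\chi_d\alpha).
\]
Let $\alpha,u\in\cW$, with $u$ narrow. Then the list $(\chi_1\alpha,\dots,\chi_d\alpha,\chi_1u,\dots,\chi_du)$ is admissible. Adding each $\chi_iu$ to $\chi_i\alpha$ shows that $\Theta$ takes the value $\sigma(\alpha+u)$ on this list. Adding the $\chi_iu$ to each other shows that it takes the value $\sigma(\alpha)\theta(\alpha,u)$. Thus
\begin{equation}\label{eq:step}
\sigma(\alpha+u)=\sigma(\alpha)\,\theta(\alpha,u).
\end{equation}

Next, given $\alpha,\beta\in\cW$, put $\beta^j=(\chi_1+\dots+\chi_j)\beta$ and $\gamma^j=\alpha*\beta^j$ for $0\leq j\leq d$. Here $j$ is an index, so that $\gamma^0=\alpha$ and $\gamma^d=\alpha*\beta$. The difference $u^j=\gamma^j-\gamma^{j-1}$ is given by $(\varphi^\alpha_t)_*(\chi_j\beta_t)$. It is supported in $(\supp\chi_j)^+$, hence narrow. By continuity, all $\gamma^j$ and $u^j$ lie in $\cW$ if $\alpha$ and $\beta$ are close enough to $0$. Since $(\gamma^{j-1})^{-1}*\gamma^j=(\beta^{j-1})^{-1}*\beta^j$, we have $\theta(\gamma^{j-1},u^j)=\theta(\beta^{j-1},\chi_j\beta)$. Applying \eqref{eq:step} $d$ times, we obtain
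\[
\sigma(\alpha*\beta)=\sigma(\alpha)\,\theta(\beta^0,\chi_1\beta)\cdots\theta(\beta^{d-1},\chi_d\beta)=\sigma(\alpha)\,\sigma(\beta).
\]
By the monodromy principle, $\sigma$ agrees near $0$ with a homomorphism on $\cP$. This homomorphism covers $q$ near $0$, and therefore everywhere.
\end{proof}

It remains to descend from $\cP$ to $\tG$.

\begin{Theorem}\label{thm:closed}
Every central extension of the abstract group $\tG$ by $A$ splits. Equivalently,
\[
\Hom\big(H_2(\tG^\delta;\Z),A\big)=0 .
\]
\end{Theorem}

\begin{proof}
Let $\sigma$ be as in Proposition~\ref{prop:global}. It maps the Polish group $\ker q$ to $A$. By Lemma~\ref{lem:dudley}, there is a neighbourhood $O$ of $0$ in $\cP$, with $O=O^{-1}$, such that $\sigma$ is trivial on $(O*O*O)\cap\ker q$. Since $q$ is open, $q(O)$ is an identity neighbourhood in $\tG$. By the choice of $O$, the formula
\[
\bar\sigma(q(\alpha))=\sigma(\alpha),\qquad\alpha\in O,
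\]
gives a well-defined section of $p$ over $q(O)$, and $\bar\sigma(ab)=\bar\sigma(a)\bar\sigma(b)$ whenever $a,b,ab\in q(O)$. The monodromy principle, now applied to $\tG$, yields a splitting. The second formulation follows from the universal coefficient theorem, because $\tG$ is perfect.
\end{proof}

\section{The second cohomology of the discrete groups}\label{sec:results}

We now translate Theorem~\ref{thm:closed} into statements about $G$ and $\cG$. Homology is taken with integer coefficients.

\subsection{Hamiltonian and exact volume-preserving diffeomorphisms}

A homomorphism $\lambda\colon\pi_1(G)\to A$ defines a central extension $E_\lambda$ of $G$ by $A$, the push-out of \eqref{eq:cover} along $\lambda$. These are the extensions that are (possibly disconnected) covering groups of $G$.

\begin{Theorem}\label{thm:main}
Let $M$ be a closed connected manifold, and let $G$ be $\Ham(M,\omega)$, or $\Diff_\ex(M,\mu)$ with $\dim M\geq3$. Let $A$ be a countable torsion-free abelian group that does not contain $\Q$. Then $\lambda\mapsto E_\lambda$ induces an isomorphism
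\[
\Hom(\pi_1(G),A)\stackrel{\sim}{\longrightarrow}H^2(G^\delta;A).
\]
\end{Theorem}

\begin{proof}
Let $E$ be a central extension of $G$ by $A$. By Theorem~\ref{thm:closed}, its pull-back to $\tG$ splits, so there is a homomorphism $\tG\to E$ over $G$. If $\lambda$ is its restriction to $\pi_1(G)$, then $E\cong E_\lambda$. If $E_\lambda$ splits, then $\lambda$ extends to a homomorphism $\tG\to A$, which vanishes because $\tG$ is perfect.
\end{proof}

Since $BG$ is simply connected with $\pi_2(BG)=\pi_1(G)$, this proves \eqref{eq:main}. For example, $\Ham(S^2)\simeq\mathrm{SO}(3)$ has fundamental group $\Z/2$, so $H^2(\Ham(S^2)^\delta;\Z)=0$.

\subsection{The full symplectic and volume-preserving groups}

Call an abelian group $C$ \emph{invisible} if $\Hom(C,A)=0$. Quotients and extensions of invisible groups are invisible. So are divisible groups, since $A$ has no nonzero divisible subgroup.

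\begin{Theorem}\label{thm:full}
Let $\cG$ be $\Symp(M,\omega)$, or $\Diff(M,\mu)$ with $\dim M\geq3$, and let $\Gamma\subseteq\cG$ be an open subgroup. Then the kernel of
\[
H_2(B\Gamma^\delta)\longrightarrow H_2(B\Gamma)
\]
has no nonzero homomorphism to $A$. If moreover the coinvariants of $\pi_0(\Gamma)$ on $\cV$ vanish, then the comparison map $H^2(B\Gamma;A)\to H^2(B\Gamma^\delta;A)$ is an isomorphism.
\end{Theorem}

\begin{proof}
Since $\tG$ is perfect, the Hochschild--Serre spectral sequence of the extension in Theorem~\ref{thm:TB} gives $H_1(\widetilde\cG_0^\delta)=\cV$, as well as an exact sequence
\[
H_2(\tG^\delta)\longrightarrow H_2(\widetilde\cG_0^\delta)\longrightarrow\Lambda^2_\Z\cV\longrightarrow0 .
\]
The left term is invisible by Theorem~\ref{thm:closed}, and the right term is divisible. So $H_2(\widetilde\cG_0^\delta)$ is invisible.

Let $F$ be the homotopy fibre of $B\Gamma^\delta\to B\Gamma$. It depends only on the universal cover of the identity component (cf.\ \cite{Mil83}), so it is also the homotopy fibre of $B\widetilde\cG_0^\delta\to B\widetilde\cG_0$. As $B\widetilde\cG_0$ is $2$-connected, $\pi_1(F)=\widetilde\cG_0^\delta$. Hence $H_1(F)=\cV$, and $H_2(F)\to H_2(\widetilde\cG_0^\delta)$ is onto. The image of $H_2(F)$ in $H_2(B\Gamma^\delta)$ is therefore a quotient of $H_2(\widetilde\cG_0^\delta)$, and is invisible. By the Serre spectral sequence, the kernel in the statement is an extension of a quotient of the divisible group $H_1(B\Gamma;\cV)$ by this image. This proves the first claim.

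If $H_0(B\Gamma;\cV)=0$, the same spectral sequence shows that $B\Gamma^\delta\to B\Gamma$ is an isomorphism on $H_1$ and is onto on $H_2$. By the first claim it induces an isomorphism on $\Hom(H_2,A)$, and the universal coefficient theorem finishes the proof.
\end{proof}

Thus an integer-valued characteristic number of flat $\Gamma$-bundles over closed oriented surfaces depends only on the underlying bundle, and not on its flat structure.

\section{Flat surface bundles}\label{sec:surfaces}

Let $\Sigma_g$ be a closed surface of genus $g\geq2$ with an area form, and let $\Mod_g$ be its mapping class group. By \cite{Mos65,EE69}, the identity component of $\Symp(\Sigma_g)$ is contractible, and $B\Symp(\Sigma_g)\simeq B\Mod_g$. In particular, $\Ham(\Sigma_g)$ is simply connected by Theorem~\ref{thm:TB}. For $g\geq4$, the group $\Mod_g$ is perfect, and one quarter of the signature is an isomorphism $H_2(\Mod_g)\to\Z$ \cite[Chapter 5]{FM12}.

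\begin{Theorem}\label{thm:surface}
For $g\geq2$, the map $H^2(\Mod_g;\Z)\to H^2(\Symp(\Sigma_g)^\delta;\Z)$ is an isomorphism. For $g\geq4$, the group $H^2(\Symp(\Sigma_g)^\delta;\Z)$ is therefore infinite cyclic, generated by one quarter of the signature class.
\end{Theorem}

\begin{proof}
A hyperelliptic involution acts as $-1$ on $\cV=H^1(\Sigma_g;\R)$. So the coinvariants vanish, and Theorem~\ref{thm:full} applies.
\end{proof}

The flux extends to a crossed homomorphism $\Symp(\Sigma_g)\to\cV$ \cite{KM05}, which identifies $\Symp(\Sigma_g)/\Ham(\Sigma_g)$ with $\cV\rtimes\Mod_g$. The first component of \eqref{eq:KM} is a nonzero multiple of the signature. The second is a cup square of this crossed homomorphism \cite{KM07}, so it factors through the second homology of the discrete group $\cV\rtimes\Mod_g$.

\begin{Corollary}
For $g\geq4$, the kernel of the Kotschick--Morita homomorphism \eqref{eq:KM} has no nonzero homomorphism to $A$.
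\end{Corollary}

\begin{proof}
Since $\Ham(\Sigma_g)$ is perfect, the sequence
\[
H_2(\Ham(\Sigma_g)^\delta)\longrightarrow H_2(\Symp(\Sigma_g)^\delta)\longrightarrow H_2(\cV\rtimes\Mod_g)\longrightarrow0
\]
is exact. Its left term is invisible by Theorem~\ref{thm:closed}. In the Hochschild--Serre spectral sequence of the split extension $\cV\rtimes\Mod_g$, the differentials leaving the bottom row vanish, and all other rows consist of rational vector spaces. Hence $H_2(\cV\rtimes\Mod_g)=H_2(\Mod_g)\oplus D$ for a rational vector space $D$. The kernel of \eqref{eq:KM} is thus an extension of $\ker(D\to S^2_\Q\R)$ by an invisible group. An additive map of rational vector spaces is $\Q$-linear, so $\ker(D\to S^2_\Q\R)$ is divisible, and hence invisible as well.
\end{proof}

\begin{Remark}
The hypothesis $\Q\not\subseteq A$ cannot be dropped from Theorem~\ref{thm:full}: the summand $S^2_\Q\R$ in \eqref{eq:KM} shows that it fails for $A=\Q$. For finite $A$, the third choice in Step~1 of Proposition~\ref{prop:vanish} is not available, and we do not know whether Theorem~\ref{thm:main} remains true.
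\end{Remark}

\appendix

\section{Two lemmas on the coefficient group}\label{app}

As before, $A$ is countable, torsion-free and does not contain $\Q$. The counting argument below goes back to Specker \cite{Spe50}.

\begin{Lemma}\label{lem:count}
\begin{itemize}
\item[(i)] For every nonzero $z\in A$ and every $N\geq1$, there is a positive multiple $N'$ of $N$ with $Nz\notin N'A$.
\item[(ii)] Let $z_k\in A$ and positive integers $N_k$ satisfy $N_kz_k\notin N_{k+1}A$ for all $k\geq 1$. Then there is no family $(u_S)_{S\subseteq\N}$ in $A$ such that, for all $S$ and $l$,
\[
u_S\equiv\sum_{k\in S,\ k\leq l}N_kz_k\pmod{N_{l+1}A}.
\]
\end{itemize}
\end{Lemma}

\begin{proof}
Since $A$ is torsion-free, $\bigcap_{j\geq1}jA$ is divisible, and hence zero. So $Nz\notin jA$ for some $j$, and $N'=jN$ satisfies (i).

For (ii), let $S\neq S'$, and let $l$ be the least element of their symmetric difference. Then $u_S-u_{S'}\equiv\pm N_lz_l\not\equiv0$ modulo $N_{l+1}A$. So $S\mapsto u_S$ would be injective, which is impossible because $A$ is countable.
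\end{proof}

The following is Dudley's theorem \cite{Dud61} if $A=\Z$. For the general case see \cite{CC19}; we include the short proof.

\begin{Lemma}\label{lem:dudley}
Every homomorphism $\psi$ from a Polish group $P$ to $A$ has open kernel.
\end{Lemma}

\begin{proof}
Suppose that $\ker\psi$ is not an identity neighbourhood, and let $d$ be a complete metric on $P$. We choose inductively elements $g_l\in P$ and integers $N_{l+1}=n_lN_l$, starting with $N_1=1$. For $S\subseteq\N$ with indicator function $j\mapsto\epsilon_j$, define
\[
y_{l+1,l}=1,\qquad y_{j,l}=g_j^{\epsilon_j}\,(y_{j+1,l})^{n_j}\quad(1\leq j\leq l).
\]
The element $y_{j,l}$ does not depend on $n_l$, and it tends to $y_{j,l-1}$ as $g_l\to1$. Choose $g_l\notin\ker\psi$ such that $d(y_{j,l},y_{j,l-1})<2^{-l}$ for all $j\leq l$ and all $S$; these are finitely many conditions. Then use Lemma~\ref{lem:count}(i) to choose $N_{l+1}$ with $N_l\psi(g_l)\notin N_{l+1}A$.

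The limits $y_j=\lim_ly_{j,l}$ exist and satisfy $y_j=g_j^{\epsilon_j}y_{j+1}^{n_j}$. Hence
\[
\psi(y_1)=\sum_{k\in S,\ k\leq l}N_k\psi(g_k)+N_{l+1}\psi(y_{l+1})
\]
for all $l$. The elements $u_S=\psi(y_1)$ contradict Lemma~\ref{lem:count}(ii).
\end{proof}

\end{document}
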